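\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Lem}{Lemma}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{{\rm p}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Lg}{\mathcal{L}}
\newcommand{\e}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\Div}{\mathop{\rm div}\nolimits}
\newcommand{\re}{\mathop{\rm Re}\nolimits}

\begin{document}

\title{Spatial growth and non-uniqueness in the Navier-Stokes and Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find the rate of spatial growth at which smooth solutions of the Navier-Stokes equation on $\R^d$ cease to be determined by their initial data. Among solutions with sublinear pressure for which $u$ and $\nabla u$ are $O(\log^\gamma|x|)$, uniqueness holds if and only if $\gamma\le 1$. The same construction gives non-uniqueness for the unforced planar Euler equation with a compactly supported initial vorticity that belongs to $L^p$ for every $p<\infty$. In both cases the vortices of an infinite row become unstable one after another, each triggered by the leading term in the far field of its neighbor.
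\end{abstract}

\section{Introduction}\label{sec:introduction}
This paper concerns the uniqueness of solutions of the Cauchy problem
\begin{equation}\label{eq:NS}
\left\{
\begin{array}{l}
u_t+u\cdot\nabla u=\nu\Delta u-\nabla\p,\quad\Div u=0,\\
u|_{t=0}=u_0,
\end{array}
\right.
\end{equation}
on $\R^d$, $d\ge2$. This is the Navier-Stokes equation if $\nu>0$ and the Euler equation if $\nu=0$. There is no external force.

Topalov \cite{Topalov} proved that the Navier-Stokes equation is locally well-posed for data in the weighted Sobolev spaces $W^{m,p}_\delta$ with $\delta+\frac dp\ge0$. He described the asymptotic terms that the pressure creates at infinity, and announced an extension to velocities of size $O(|x|^\beta)$, $\beta<1/2$. In these spaces each derivative gains a power of $|x|$, so that $\nabla u$ is bounded even when $u$ is not. We ask how much growth the equation tolerates without such a gain. For the heat equation the answer is Tychonoff's rate $e^{C|x|^2}$. We show that for \eqref{eq:NS} it is $\log|x|$, and that the asymptotic terms are the reason.

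A condition on the pressure is needed to exclude the solutions $u=c(t)$, $\p=-c'(t)\cdot x$. For $\gamma\ge0$ and $T>0$, let $\Lg^\gamma_T$ be the class of smooth solutions $(u,\p)$ on $\R^d\times[0,T]$ such that
\[
\sup_{x,t}\frac{|u(x,t)|+|\nabla u(x,t)|}{\log^\gamma(e+|x|)}<\infty
\quad\text{and}\quad \p(x,t)=o(|x|)\ \text{ as }|x|\to\infty\text{ for each }t.
\]

\begin{Th}\label{th:NS}
Assume that $d\ge2$ and $\nu>0$.
\begin{itemize}
\item[(a)] If $\gamma\le1$, then two solutions in $\Lg^\gamma_T$ with the same initial data have the same velocity.
\item[(b)] If $\gamma>1$, then there exist a divergence free vector field $u_0$ with
\[
|\partial^\alpha u_0(x)|\le C_\alpha\log^\gamma(e+|x|)\quad\text{for all }\alpha
\]
and two global solutions of \eqref{eq:NS} that belong to $\Lg^\gamma_T$ for every $T>0$ and whose vorticities do not coincide on any interval $[0,T]$. Their velocities and pressures, and each of their derivatives, are bounded by a power of $\log(e+|x|)$, locally uniformly in $t\ge0$.
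\end{itemize}
\end{Th}

Theorem \ref{th:NS} is proven in Section \ref{sec:NS}. Item (a) is a short energy estimate, and the main point is item (b). The solutions in (b) are planar flows, extended trivially if $d\ge3$. They belong to all the spaces defined by $\langle x\rangle^\delta\partial^\alpha u\in L^p$, $|\alpha|\le m$, with $\delta+\frac dp<0$, where $\langle x\rangle:=\sqrt{1+|x|^2}$. Hence uniqueness fails at every positive algebraic rate of growth if all derivatives carry the same weight.

In the absence of viscosity the vortices in the construction can be made small, and the solutions then have finite energy. For $d=2$ and $\nu=0$ we consider weak solutions with
\begin{equation}\label{eq:class}
u\in C\big([0,\infty),L^2\big)\cap L^\infty\big([0,\infty),W^{1,p}\big)\quad\text{for all }2\le p<\infty .
\end{equation}
Such solutions conserve energy, and their vorticity is transported by a measure preserving flow \cite{DL}.

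\begin{Th}\label{th:Euler}
Assume that $d=2$, $\nu=0$, and $\gamma>1$. There exist a steady solution $u_0\in L^2(\R^2)$ with
\begin{equation}\label{eq:Lp}
\|\nabla u_0\|_{L^p}\le C p^\gamma,\quad 1\le p<\infty,
\end{equation}
and a non-steady solution $u$ of \eqref{eq:NS} in the class \eqref{eq:class} with initial data $u_0$. One can arrange either of the following:
\begin{itemize}
\item[(i)] $u_0$ has compact support and is smooth outside of one point;
\item[(ii)] $u(t)\in C^\infty(\R^2)$ for $0\le t\le1$.
\end{itemize}
\end{Th}

Theorem \ref{th:Euler} is proven in Section \ref{sec:Euler}. By delaying $u$ in time one obtains a continuum of solutions with the same data. In particular, Yudovich's uniqueness theorem \cite{Y1} does not extend to vorticities in $\bigcap_{p<\infty}L^p$.

The range of $\gamma$ is again optimal, by Yudovich's own argument. If \eqref{eq:Lp} holds with $\gamma=1$, then $E:=\|u-u_0\|_{L^2}^2$ satisfies $E'\le CpE^{1-1/p}$. Hence $E(t)\le(Ct)^p$ for all large $p$, and $u$ is steady. This optimality refers to bounds on $\nabla u_0$. In terms of the vorticity $\omega_0$ alone, uniqueness is known for $\|\omega_0\|_{L^p}\le C\log p$ and slightly beyond \cite{Y2}, and we do not close the gap between $\log p$ and $p^\gamma$.

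\medskip

Both theorems rest on the following mechanism. Take a row of distant copies of one unstable radial vortex with zero circulation, the $n$-th copy having strength $\kappa^{-n}$ with $0<\kappa<1$. A radial vortex of this kind has no far field. Once its instability has developed, it produces the asymptotic term of order $|x|^{-3}$, and this term strains its neighbors. The strain is very weak, but a fast vortex amplifies it in a short time. The times needed are summable, so a disturbance can arrive from $n=\infty$.

The difficulty is that little is known about a vortex after it has left the linear regime. We use two facts to get around this. First, the coefficient of its asymptotic term grows at most linearly in time, whatever the motion. Second, the neighbor responds only to one value of the Laplace transform of this coefficient. In the limit $n\to\infty$ this is the transform of a fixed non-zero function, and we choose $\kappa$ so as to avoid its zeros.

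\medskip

We conclude with a discussion of related work. The instantaneous appearance of an algebraic far field was studied in \cite{DS,BM}, and complete expansions are given in \cite{MT,Topalov}. Uniqueness of non-decaying viscous flows, under boundedness assumptions on the velocity or its gradient and growth assumptions on the pressure, is proven in \cite{GM,GIKM,KV}. For the Euler equation, growth $O(|x|^\beta)$ with $\beta<1/2$ is treated in \cite{MT} and, for planar flows with bounded vorticity, in \cite{CK}.

Vishik \cite{Vishik} proved non-uniqueness for the planar Euler equation with vorticity in $L^p$ in the presence of a force that sustains an unstable radial vortex (see also \cite{CFMS}). Without a force, Bru\`e, Colombo, and Kumar \cite{BCK} obtained non-uniqueness by convex integration for some $p>1$ close to one. We are not aware of an earlier proof of Theorem \ref{th:Euler} or of Theorem \ref{th:NS}\,(b).

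For the three-dimensional Navier-Stokes equation, non-uniqueness was obtained in \cite{ABC} with a force, and in \cite{CP,HQSZ} without a force for rough data. The closest of these works to ours is that of Hou, Qin, Song, and Zhang \cite{HQSZ}, in which the stress generated by an instability at one scale seeds the next larger scale. The idea that a cascade of instabilities destroys predictability in finite time is due to Lorenz \cite{Lorenz}.

Our vortex is a smoothing of the two-step vortex of Flierl \cite{Flierl}. The device of smoothing a piecewise constant unstable vortex is taken from \cite{CFMS}. The arguments in Section \ref{sec:instability} use ideas from the theory of nonlinear instability \cite{BGS} and of unstable manifolds \cite{LZ}.

\section{Consequences from the instability of a vortex}\label{sec:instability}
In this Section we show how an instability passes from one vortex to the next. We write $\|\cdot\|$ for the norm in $L^1(\R^2)$ and for the corresponding operator norm, and $B_\rho$ for the disk of radius $\rho$ centered at zero. We set
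\[
\zeta:=y_1+iy_2=re^{i\theta},\quad\nabla^\perp:=(-\partial_2,\partial_1),\quad K(y):=\frac{(-y_2,y_1)}{2\pi|y|^2}.
\]
With $[W]:=\big\||K|*|\nabla W|\big\|_{L^\infty}$ we have the elementary bounds
\begin{equation}\label{eq:BS}
\|K*z\|_{L^\infty}\le C\|z\|^{1/2}\|z\|_{L^\infty}^{1/2},\qquad\|(K*z)\cdot\nabla W\|\le[W]\,\|z\| .
\end{equation}

A vortex placed in a divergence free external field $b$ obeys
\begin{equation}\label{eq:V}
W_s+(K*W+b)\cdot\nabla W=\nu\Delta W .
\end{equation}
Assume that $W$ has zero mean and decays rapidly, and set $M_j:=\int W\zeta^j\,dy$. We identify $b$ with $b_1+ib_2$. Since $\zeta^j$ is harmonic and $K$ is odd,
\begin{equation}\label{eq:moments}
\dot M_1=\int Wb\,dy,\qquad\dot M_2=Q(W)+2\int W\zeta b\,dy,
\end{equation}
where
\[
Q(W):=\frac{i}{2\pi}\iint W(y)W(y')\,\frac{\zeta-\zeta'}{\bar\zeta-\bar\zeta'}\,dy\,dy' .
\]
The kernel of $Q$ is bounded, and $Q$ vanishes on radial functions. Outside of a disk $B_\rho$ that contains the support of $W$,
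\begin{equation}\label{eq:multipole}
K*W=-\frac1{2\pi}\nabla^\perp\re\sum_{j\ge1}\frac{M_j}{j\,\zeta^j}.
\end{equation}

For a radial $\omega_*\in C^\infty_c(B_2)$ with zero mean, the field $u_*:=K*\omega_*$ is a steady solution of the Euler equation supported in $B_2$. We set
\[
\B z:=-(K*z)\cdot\nabla\omega_*,\qquad L:=-u_*\cdot\nabla+\B,\qquad\Phi:=\nabla^\perp(\zeta^2)\cdot\nabla\omega_* .
\]
The map $y\mapsto K(\cdot-y)\cdot\nabla\omega_*$ is continuous with values in $L^1$ and vanishes at infinity. Hence $\B$ is a limit, in the operator norm on $L^1$, of finite rank operators with kernels in $C_c^\infty\otimes C_c^\infty$. The following Proposition is proven in Appendix \ref{ap:vortex}.

\begin{Prop}\label{prop:vortex}
One can choose $\omega_*$ so that the group $e^{sL}$ on $L^1$ has the following properties.
\begin{itemize}
\item[(i)] For each $\beta>0$ the spectrum of $L$ in $\{\re z\ge\beta\}$ is finite. If no eigenvalue has real part $\beta$, then the corresponding spectral projection $P_\beta$ has finite rank, its range consists of functions in $C_c^\infty(B_2)$ with zero mean, and there are $0<\beta_-<\beta<\beta_+$ with
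\[
\|e^{sL}(I-P_\beta)\|\le Ce^{\beta_-s},\qquad\|e^{-sL}P_\beta\|\le Ce^{-\beta_+s},\qquad s\ge0 .
\]
\item[(ii)] The spectrum in $\{\re z\ge1/8\}$ consists of two algebraically simple eigenvalues $\mu,\bar\mu$ with $\re\mu=1$. The projection for $\mu$ is $z\mapsto\ell(z)\phi$, where $\ell$ is a bounded functional and $\phi=g(r)e^{2i\theta}$.
\item[(iii)] We have $\int gr^2\,dy\ne0$, $\ell(\Phi)\ne0$, and $\ell(\bar\Phi)=0$.
\end{itemize}
\end{Prop}

We fix this $\omega_*$ and set $P:=P_{1/8}$. For real $z$ we have $Pz=2\re(\ell(z)\phi)$. Since rotations preserve the norm, $\|e^{sL}Pz\|=e^s\|Pz\|$.

Let $U$ be a bounded, divergence free, log-Lipschitz vector field, and denote by $G(s,s')$ the solution operator of
\begin{equation}\label{eq:linear}
z_s+U\cdot\nabla z-\nu\Delta z=\B z .
\end{equation}
We always have $\|G(s,s')\|\le e^{\|\B\|(s-s')}$.

\begin{Lem}\label{lem:G}
For each $S>0$ there exists $\delta>0$ with the following property. If $0\le s-s'\le S$, $0\le\nu\le\delta$, and $|U-u_*|\le\delta$ on $B_{1/\delta}\times[s',s]$, then
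\[
\|G(s,s')-e^{(s-s')L}\|\le3 .
\]
For each fixed $z\in L^1$ we have $\|G(s,s')z-e^{(s-s')L}z\|\to0$ as $\delta\to0$, uniformly under these conditions.
\end{Lem}

\begin{proof}
Let $T$ be the solution operator of \eqref{eq:linear} with $\B$ removed. Let $T_0$ and $G_0$ be the operators $T$ and $G$ for $U=u_*$ and $\nu=0$. Both $T$ and $T_0$ are contractions on $L^1$.

A function in $C_c^\infty$ transported by $u_*$ solves the equation for $T$, or its adjoint, up to an error $O(\delta)$ in $L^1\cap L^\infty$. Hence $T-T_0\to0$ strongly and, by the approximation property of $\B$,
\[
\|(T-T_0)\B\|+\|\B(T-T_0)\|\to0 .
\]
Duhamel's formula gives
\[
G-G_0=T-T_0+\int(T-T_0)\B G_0+\int T\B(G-G_0).
\]
We apply $\B$ and use Gronwall's inequality to get $\|\B(G-G_0)\|\to0$. Both integrals therefore tend to zero in norm, while $\|T-T_0\|\le2$.
\end{proof}

We call a solution $W\in L^\infty(\R,L^1\cap L^\infty)$ of \eqref{eq:V} with $b=0$ and $\nu=0$ {\em departing} if $W\not\equiv\omega_*$ and $\|W(s)-\omega_*\|=O(e^{2s/3})$ as $s\to-\infty$.

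\begin{Prop}\label{prop:departing}
Any two departing solutions differ by a rotation and a shift in time. For a departing solution, the function $m(s):=\int_{-\infty}^sQ(W(s'))\,ds'$ does not vanish identically.
\end{Prop}

\begin{proof}
Let $s\le0$, $w:=W-\omega_*$, and $v:=K*w$. Then $w$ solves \eqref{eq:linear} with $U=u_*+v$ and $\nu=0$, so that
\[
w(s)=\int_{-\infty}^sT(s,s')\B w(s')\,ds' .
\]
The operator $\B$ maps $L^1$ to $L^{3/2}$, $L^{3/2}$ to $L^6$, and $L^1\cap L^6$ to $L^\infty$. Hence $\|w(s)\|_{L^\infty}\le Ce^{2s/3}$, and the same bound holds for the supremum and the log-Lipschitz constant of $v$. Since $u_*$ is tangent to circles, the supports of $w(s)$ lie in a fixed disk.

The flow $\mathcal R_s$ of $u_*$ rotates each circle, so its derivatives grow at most polynomially in $s$. The function $w\circ\mathcal R_s$ is transported by $(D\mathcal R_s)^{-1}v\circ\mathcal R_s$ with source $(\B w)\circ\mathcal R_s$. The log-Lipschitz norm of this field is integrable on $(-\infty,0]$, and therefore its flow maps are uniformly H\"older continuous. It follows that $\|w(s)\|_{C^\alpha}\le C\langle s\rangle^Ce^{2s/3}$ for some $\alpha>0$. Then $v$ is Lipschitz with the same bound. Repeating the argument, we obtain $\|\nabla w(s)\|_{L^\infty}\le Ce^{3s/5}$.

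Thus $w_s=Lw+O(e^{6s/5})$ in $L^1$. By Duhamel's formula and Proposition \ref{prop:vortex}, there is $c\in\mathbb C$ with
\begin{equation}\label{eq:leading}
w(s)=\re\big(ce^{\mu s}\phi\big)+O(e^{6s/5}).
\end{equation}
Suppose that $w_1$ and $w_2$ have the same $c$. Their difference $z$ is $O(e^{6s/5})$. It solves \eqref{eq:linear} with $U=u_*+v_1$ and with the additional source $-(K*z)\cdot\nabla w_2$, whose norm is $o(\|z\|)$ as $s\to-\infty$. For a large fixed $S$ and all sufficiently negative $s$, Lemma \ref{lem:G} gives
\[
\|z(s+S)\|\le(Ce^S+4)\|z(s)\|\le e^{11S/10}\|z(s)\| .
\]
Since $11/10<6/5$, iteration from $-\infty$ shows that $z(s)=0$ for these $s$. By Yudovich's theorem, $z\equiv0$.

Hence $c$ determines the solution. Taking $w_2=0$ shows that $c\ne0$ for a departing solution. Rotations and shifts in time act transitively on the values $c\ne0$, which proves the first statement. Finally, $m(s)=\int w(s)\zeta^2\,dy$ by \eqref{eq:moments}. This is non-zero for very negative $s$ by \eqref{eq:leading} and Proposition \ref{prop:vortex}\,(iii).
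\end{proof}

The function $m$ is $O(e^{2s/3})$ as $s\to-\infty$. Since $Q(W)$ is bounded, it is $O(s)$ as $s\to+\infty$. Its Laplace transform
\[
\widehat m(z):=\int_\R e^{-zs}m(s)\,ds
\]
is therefore holomorphic, and not identically zero, in the strip $0<\re z<2/3$. By Proposition \ref{prop:departing}, its zeros do not depend on the choice of the departing solution. Given $\gamma>1$, we can thus fix $\kappa>0$ such that
\begin{equation}\label{eq:kappa}
\kappa^{1/\gamma}\le\tfrac1{100},\qquad\kappa^{1-1/\gamma}\le\tfrac1{100},\qquad\kappa[\omega_*]\le\tfrac1{24},\qquad\widehat m(\kappa\mu)\ne0,
\end{equation}
where the last condition holds for every departing solution. We set
\[
\lambda_n:=\kappa^{-n},\qquad\tau_n:=\lambda_n^{1/\gamma},\qquad R_n:=e^{\tau_n},\qquad T_n:=20\,\tau_{n+1}/\lambda_n .
\]
Then $R_{n+1}\ge R_n^{100}$, the times $T_n$ decrease to zero, and any power of $\lambda_n$ is eventually smaller than any positive power of $R_n$.

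\medskip

Assume that for all $N\ge n\ge n_1$ we are given two smooth solutions $W_n$ and $\wt W_n$ of \eqref{eq:V} on $0\le s\le\lambda_n$, with viscosity $\nu_n$ and external fields $b_n$ and $\wt b_n$. These fields are smooth and are bounded together with their gradients. We suppress the dependence on $N$. Let $R_{n+1}^{-5}\le\e_n\le R_{n+1}^{-3}$, and define
\begin{gather*}
Z_n:=\wt W_n-W_n,\qquad\sigma_n(s):=\int_0^{s/\kappa}\big(Q(\wt W_{n+1})-Q(W_{n+1})\big)\,ds',\qquad\sigma_N:=0,\\
\M F(s):=\sup_{0\le s'\le s}e^{(s-s')/4}F(s'),\qquad h_n:=\M\big(\|Z_n\|+\e_n|\sigma_n|+\e_nR_{n+1}^{-1/4}\big).
\end{gather*}
One should think of $\sigma_n$ as the signal that the $n$-th vortex receives from its neighbor. In the following hypotheses the limits are taken as $n\to\infty$, uniformly in $N\ge n$ and $0\le s\le20\,\tau_{n+1}$.
\begin{itemize}
\item[(H1)] $W_n$ and $\wt W_n$ are uniformly bounded in $L^1\cap L^\infty$ on $[0,\lambda_n]$. Moreover, $Z_n(0)=0$ for $n<N$, and $Z_N(0)=R_{N+1}^{-1}\re\phi$.
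\item[(H2)] $\nu_n\to0$, $\wt b_n\to0$ uniformly on bounded sets, and $\sup_y\langle y\rangle^4|\nabla(W_n-\omega_*)|\to0$.
\item[(H3)] $\big\|(\wt b_n-b_n)\cdot\nabla W_n+\e_n\re(\sigma_n\Phi)\big\|=o(h_n)$.
\end{itemize}

\begin{Prop}\label{prop:chain}
Assume (H1)--(H3). There exist $\eta>0$ and $n_0$ such that for all $N\ge n\ge n_0$ there is a time $s_n\in[0,10\,\tau_{n+1}]$ with
\begin{equation}\label{eq:fires}
\|PZ_n(s_n)\|\ge\eta\qquad\text{and}\qquad\|Z_n(s)\|\le e^{2(s-s_n)/3}\ \text{ for }0\le s\le s_n .
\end{equation}
\end{Prop}

\begin{proof}
We first fix the constants. Let $C_0$ be such that $\|P\|\le C_0$ and $\|e^{sL}(I-P)\|\le C_0e^{s/8}$, and set $C_1:=2C_0+7$. Choose $S$ so large that $\|e^{SL}\|+3\le e^{3S/2}$ and
\begin{equation}\label{eq:S}
e^S-C_0C_1e^{S/4}\ge\max\Big\{e^{3S/4},\ \tfrac12\big(e^S+(C_1+2)e^{S/4}\big)\Big\}.
\end{equation}
The function $Z:=Z_n$ solves \eqref{eq:linear} with $U=K*\wt W_n+\wt b_n$ and with the additional source
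\begin{equation}\label{eq:f}
\begin{split}
f&=-(K*Z)\cdot\nabla(W_n-\omega_*)-(\wt b_n-b_n)\cdot\nabla W_n\\
&=\e_n\re(\sigma_n\Phi)+o(h_n).
\end{split}
\end{equation}
By \eqref{eq:BS} and (H2) there is $\eta_0>0$ such that, for large $n$, Lemma \ref{lem:G} applies with this $S$ as long as $\|Z\|\le\eta_0$. Set $C_2:=2e^{(\|\B\|+2)S}$ and choose $\eta>0$ with $C_2\eta\le\min(\eta_0,e^{-S})$.

We say that $n$ {\em fires} if \eqref{eq:fires} holds for some $s_n\le10\,\tau_{n+1}$. Consider any sequence of pairs $(n,N)$ with $n\to\infty$ along which either $n=N$, or $n<N$ and $n+1$ fires. We will show that $n$ fires along a subsequence. The Proposition then follows by contradiction and downward induction on $n$.

\medskip
\noindent{\em Step 1: the signal.} Assume that $n+1$ fires, and consider the functions $\wt W_{n+1}(s_{n+1}+s)$ on bounded intervals of $s$. They are bounded in $L^1\cap L^\infty$, and we claim that they are tight in $L^1$. Indeed, at the time $\max(0,s_{n+1}-q)$ the function $\wt W_{n+1}$ is within $e^{-2q/3}+o(1)$ of $\omega_*$. Testing the inequality for $|\wt W_{n+1}|$ with a cut-off at a fixed radius $\rho\ge2$, we see that its mass outside of $B_{2\rho}$ at the time $s_{n+1}+s$ is at most
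\[
e^{-2q/3}+C(q+|s|)/\rho+o(1).
\]
This proves the claim.

By the equation and (H2), a subsequence converges weakly in $L^1$ for each $s$, with locally uniform convergence of the velocities. The limit $W$ solves the Euler equation, and $\|P(W(0)-\omega_*)\|\ge\eta$. If $s_{n+1}$ were bounded, $W$ would be equal to $\omega_*$ at a finite time and hence steady. So we may assume that $s_{n+1}\to\infty$. By \eqref{eq:fires}, $W$ is then a departing solution. Let $m$ be the corresponding function from Proposition \ref{prop:departing}.

Set $s_0:=\kappa s_{n+1}$ and $\chi(s):=\min(e^{2s},e^{s/4})$. We have
\[
|Q(\wt W_{n+1})-Q(W_{n+1})|\le C\min(1,\|Z_{n+1}\|).
\]
The kernel of $Q$ is bounded and is continuous off the diagonal, so $Q$ passes to the limit along our bounded and tight sequence. By \eqref{eq:fires} and dominated convergence,
\begin{equation}\label{eq:signal}
|\sigma_n(s)|\le C\chi(s-s_0),\qquad\sigma_n(s_0+s)\to m(s/\kappa)\ \text{ locally uniformly.}
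\end{equation}
By \eqref{eq:kappa}, $s_0\le10\kappa\tau_{n+2}\le\tau_{n+1}/10$. Hence $\chi(s-s_0)\ge R_{n+1}^{-1/5}$ for $s\ge0$.

If $n=N$ we set $s_0:=0$. In both cases
\[
h_n(s)\le\M\|Z\|(s)+C\e_n\chi(s-s_0).
\]
By \eqref{eq:f} we can therefore fix a large constant $A$ so that, for large $n$,
\begin{equation}\label{eq:z}
\|f\|\le\frac{z}{C_2Se^{\|\B\|S}}\le z,\qquad\text{where}\quad z(s):=\M\|Z\|(s)+A\e_n\chi(s-s_0).
\end{equation}

\medskip
\noindent{\em Step 2: the unstable mode becomes dominant.} We claim that there is a time $s^0=s_0+q$, with $q\ge0$ fixed, at which
\begin{equation}\label{eq:cone}
z(s)\le2\|PZ(s)\| .
\end{equation}
If $n=N$, this holds with $q=0$ by (H1).

Let $n<N$. As long as $\|Z\|\le\eta_0$, Lemma \ref{lem:G} and the choice of $S$ give $\|G(s,s')\|\le Ce^{3(s-s')/2}$. We also have $Z(0)=0$ and $\|f\|\le C\e_ne^{2(s-s_0)}+o(\M\|Z\|)$. Duhamel's formula then yields
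\begin{equation}\label{eq:early}
\|Z(s)\|\le C\e_ne^{2(s-s_0)} .
\end{equation}
Since $\e_n\to0$, this estimate holds up to the time $s_0+q$ for any fixed $q$ and large $n$, and $U\to u_*$ locally uniformly up to that time. By \eqref{eq:signal}, the last statement of Lemma \ref{lem:G}, and dominated convergence,
\[
\e_n^{-1}Z(s_0+s)\to Z_\infty(s):=\int_{-\infty}^se^{(s-s')L}\re\big(m(s'/\kappa)\Phi\big)\,ds'
\]
in $L^1$, locally uniformly in $s$. Proposition \ref{prop:vortex} gives, as $s\to+\infty$,
\[
Z_\infty(s)=\re\big(ce^{\mu s}\phi\big)+O(e^{s/4}),\qquad c=\kappa\,\ell(\Phi)\,\widehat m(\kappa\mu).
\]
By \eqref{eq:kappa}, $c\ne0$. Hence \eqref{eq:cone} holds at $s^0=s_0+q$ for a large fixed $q$ and all large $n$, and $\|PZ(s^0)\|$ is comparable to $\e_n$.

\medskip
\noindent{\em Step 3: growth.} Assume that \eqref{eq:cone} holds at a time $s\ge s_0$ and that $a:=\|PZ(s)\|<\eta$. By \eqref{eq:z} and Gronwall's inequality, $z\le C_2a\le\eta_0$ on $[s,s+S]$. Lemma \ref{lem:G} and \eqref{eq:z} then give, for $0\le s'\le S$,
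\[
\|Z(s+s')-e^{s'L}PZ(s)\|\le\big(2C_0e^{s'/8}+6+1\big)a\le C_1e^{s'/4}a .
\]
Consequently,
\[
z(s+S)\le\big(e^S+(C_1+2)e^{S/4}\big)a,\qquad\|PZ(s+S)\|\ge\big(e^S-C_0C_1e^{S/4}\big)a .
\]
By \eqref{eq:S}, the inequality \eqref{eq:cone} holds at $s+S$, and $\|PZ\|$ has grown at least by the factor $e^{3S/4}$.

Let $s_n$ be the first of the times $s^0+kS$ at which $\|PZ\|\ge\eta$. Since $\|PZ(s^0)\|\ge cR_{n+1}^{-5}$ for some $c>0$,
\[
s_n\le\tfrac1{10}\tau_{n+1}+\tfrac{20}3\tau_{n+1}+O(1)\le10\,\tau_{n+1}.
\]
Since $\|PZ(s^0)\|\to0$, we also have $s_n-s^0\to\infty$. For $s^0\le s\le s_n$ the estimates above give
\[
\|Z(s)\|\le C_2\eta e^Se^{3(s-s_n)/4}\le e^{3(s-s_n)/4}.
\]
For $s<s^0$, \eqref{eq:early} and Step 2 give $\|Z(s)\|\le Ce^{3(s-s_n)/4}$, which is at most $e^{2(s-s_n)/3}$ for large $n$. Hence $n$ fires.
\end{proof}

\section{Proof of Theorem \ref{th:Euler}}\label{sec:Euler}
In this Section $\nu=0$, and we apply Proposition \ref{prop:chain} to vortices of radius comparable to $a_n:=R_n^{-1}$. We identify $\R^2$ with $\mathbb C$. We set $x_n:=2^{-n}$ in case (i), $x_n:=n$ in case (ii), and $d_n:=|x_n-x_{n+1}|$. In both cases $|x_j-x_k|\ge d_j\ge d_k\ge2^{-k-1}$ for $j<k$. For a large $n_1$ we define
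\[
u_0:=\sum_{n\ge n_1}\lambda_na_n\,u_*\Big(\frac{x-x_n}{a_n}\Big),\qquad\omega_{0,n}:=\lambda_n\,\omega_*\Big(\frac{x-x_n}{a_n}\Big).
\]
The terms have disjoint supports, so $u_0$ is a steady solution. Moreover,
\[
\|\nabla u_0\|_{L^p}\le C\sum_n\tau_n^\gamma e^{-2\tau_n/p}\le Cp^\gamma .
\]

Let $u^N$ be the smooth global solution with initial vorticity $\sum_{n_1\le n\le N}\omega_{0,n}$, where in the last term we replace $\omega_*$ by $\omega_*+R_{N+1}^{-1}\re\phi$. Let $\omega_n$ be the $n$-th term transported by $u^N$, and let $u_n:=K*\omega_n$. Define $X_n(t)$ and $\wt W_n$ by
\[
\dot X_n=\sum_{k\ne n}u_k(X_n,t),\quad X_n(0)=x_n,\qquad\wt W_n(y,\lambda_nt):=\lambda_n^{-1}\omega_n(X_n+a_ny,t).
\]
Then $\wt W_n$ solves \eqref{eq:V} with
\[
\wt b_n(y)=\frac1{\lambda_na_n}\sum_{k\ne n}\big(u_k(X_n+a_ny)-u_k(X_n)\big).
\]
We take $W_n:=\omega_*$, $b_n:=0$, and $\e_n:=\frac3{4\pi\kappa}(a_{n+1}/d_n)^4$. Hypothesis (H1) is clear. Below, quantities that belong to different vortices are evaluated at the same time $t$.

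\medskip
\noindent{\em Step 1: the vortices stay apart.} We claim that, for $n_1$ large and $t\le1$,
\begin{equation}\label{eq:apart}
\operatorname{supp}\wt W_k\subset B_{\lambda_k^2},\qquad|X_j-X_k-(x_j-x_k)|\le\tfrac t4|x_j-x_k| .
\end{equation}
Assume that the first property and the bound $|X_j-X_k|\ge\frac12|x_j-x_k|$ hold up to some time. The disks $D_k$ with center $X_k$ and radius $d_k/8$ are then disjoint. Since $u_*$ is supported in $B_2$, only $Z_k$ contributes to $u_k$ outside of $D_k$. Using that $\lambda_ka_kd_k^{-2}$ is small, we obtain for $x,x'\notin D_k$
\begin{equation}\label{eq:Lip}
|u_k(x)|\le a_k\|Z_k\|\,|x-X_k|,\qquad|u_k(x)-u_k(x')|\le a_k\|Z_k\|\,|x-x'| .
\end{equation}
Hence $|\dot X_j-\dot X_k|\le\delta|X_j-X_k|$, where $\delta:=C\sum_{k\ge n_1}a_k$ is small. By \eqref{eq:BS}, a particle $x(t)$ in the support of $\omega_k$ satisfies
\[
|\dot x-\dot X_k|\le\delta|x-X_k|+C\lambda_ka_k .
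\]
These inequalities improve the assumptions, and \eqref{eq:apart} follows by continuity. By \eqref{eq:Lip},
\begin{equation}\label{eq:b}
|\wt b_j(y)|\le\lambda_j^{-1}|y|\sum_{k\ne j}a_k\|Z_k\|\qquad\text{for }|y|\le\lambda_j^2 .
\end{equation}
This proves (H2).

\medskip
\noindent{\em Step 2: proof of (H3).} Fix $n$, let $t\le T_n$, and regard all quantities as functions of $s=\lambda_nt$. Set
\[
Y:=\sum_{k<n}a_k\|Z_k\|,\qquad H:=h_n+\M Y .
\]
The function $e^{-s/4}H(s)$ is non-decreasing, and $H\ge ca_{n+1}^{17/4}$. The vortices with $k\ge n+2$ contribute $O(a_{n+1}^{100})=o(H)$ to the sum in \eqref{eq:b}.

Consider next the vortex $n+1$, which is absent if $n=N$. By \eqref{eq:b}, $|\wt b_{n+1}|\le C|y|H$ on its support. Hence, by \eqref{eq:moments} and (H1), the moments of $\wt W_{n+1}$ satisfy
\[
|M_1|+|M_2-\sigma_n|\le\lambda_n^CH .
\]
Outside of $D_{n+1}$, the expansion \eqref{eq:multipole} therefore gives
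\[
\nabla u_{n+1}=-\frac{\lambda_{n+1}a_{n+1}^4}{4\pi}\,\nabla\nabla^\perp\re\frac{\sigma_n}{(x-X_{n+1})^2}+O\big(\lambda_n^C(a_{n+1}^3H+a_{n+1}^5)\big).
\]
The error is $o(H)$, and the whole expression is $O(\lambda_nH)$.

For $|x-X_n|\le2a_n$ we have $x-X_{n+1}=(x_n-x_{n+1})(1+o(1))$, by \eqref{eq:apart} and since $T_n\to0$. The vortices with $k<n$ contribute $O(Y/\lambda_n)=o(H)$ to $\wt b_n$ on $B_2$. Thus
\begin{equation}\label{eq:strain}
\wt b_n=-\e_n\nabla^\perp\re(\sigma_n\zeta^2)+o(H)\qquad\text{on }B_2 .
\end{equation}

It remains to compare $H$ with $h_n$. For $k<n$, the equation for $Z_k$ gives
\[
\frac{d}{dt}\|Z_k\|\le\lambda_k[\omega_*]\,\|Z_k\|+C\lambda_nH .
\]
By \eqref{eq:kappa}, $\frac{dY}{ds}\le\frac18Y+C\delta H$. Since $Y(0)=0$, we get $\M Y\le8C\delta H\le H/2$ for $n_1$ large. Hence $H\le2h_n$, and (H3) follows from \eqref{eq:strain}.

\medskip
\noindent{\em Step 3: the limit $N\to\infty$.} The energy and the $L^p$ norms of the vorticity are conserved. Hence $u^N$ is bounded in $W^{1,p}$, and $\partial_tu^N$ in $L^p$, for all $2\le p<\infty$, uniformly in $t$ and $N$. A subsequence converges locally uniformly to a solution $u$ in the class \eqref{eq:class} with initial data $u_0$.

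Suppose that $u=u_0$ on $[0,T_n]$ for some $n\ge n_0$. Since $u_0\cdot\nabla\omega_{0,k}=0$, for each fixed $k$ and $t\le T_n$ we have
\[
\|\omega_k(t)-\omega_{0,k}\|\le\int_0^{T_n}\|(u^N-u_0)\cdot\nabla\omega_{0,k}\|\,dt\to0\qquad\text{as }N\to\infty .
\]
By \eqref{eq:BS}, the sum $\sum_{k\ne n}u_k$ then tends to zero uniformly near $x_n$. Hence $X_n\to x_n$ and $\|Z_n\|\to0$, uniformly on $[0,T_n]$. This contradicts Proposition \ref{prop:chain}. Therefore $u$ is not steady.

In case (ii), only finitely many of the disks $D_k$ meet a given bounded set. For $t\le1$, the function $\omega_k$ is transported by $K*\omega_k$ plus a field that is harmonic and uniformly bounded on $D_k$. The classical regularity estimates for planar flows \cite{MB} bound all derivatives of $\omega_k$ independently of $N$. Hence $u(t)\in C^\infty$ for $0\le t\le1$. This proves Theorem \ref{th:Euler}.\qed

\section{Proof of Theorem \ref{th:NS}}\label{sec:NS}
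In this Section $\nu>0$. We begin with the uniqueness statement.

\begin{proof}[Proof of Theorem \ref{th:NS}\,(a)]
Let $(u,\p)$ and $(\wt u,\wt\p)$ be the two solutions. Set $w:=\wt u-u$, $v:=\wt u+u$, and $q:=\wt\p-\p$. Then
\[
-\Delta q=\partial_i\partial_j(w_iv_j)=\Div(w\cdot\nabla v).
\]
Let $E$ be the fundamental solution of $-\Delta$, and let $\varphi\in C_c^\infty$ be equal to one near zero. We claim that
\begin{equation}\label{eq:pressure}
\nabla q=\nabla\partial_j(\varphi E)*(w\cdot\nabla v_j)+\nabla\partial_i\partial_j\big((1-\varphi)E\big)*(w_iv_j).
\end{equation}
The difference of the two sides is harmonic, so it is equal to its convolution with a radial mollifier of radius $R$. At a fixed point, the mollified left side tends to zero as $R\to\infty$ because $q=o(|x|)$. The mollified right side is the convolution of $w\otimes v$ with a kernel of size $O\big((R+|x|)^{-d-1}\big)$, and it also tends to zero. This proves \eqref{eq:pressure}.

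Let $\rho:=\langle x\rangle^{-d-1}$, and let $\|\cdot\|_\rho$ be the norm in $L^2(\rho\,dx)$. The first operator in \eqref{eq:pressure} is bounded on $L^2$ and has a compactly supported kernel. The kernel of the second is $O(\rho)$, and $\rho*\rho\le C\rho$. Both operators are therefore bounded on $L^2(\rho\,dx)$. Since $|\nabla\rho|+|\Delta\rho|\le C\rho$, the energy estimate for $w$ gives, for every $R\ge2$,
\[
\frac{d}{dt}\|w\|_\rho\le C\big\|\log(e+|x|)\,w\big\|_\rho\le C\log R\,\|w\|_\rho+CR^{-1/4}.
\]
Thus $\|w(t)\|_\rho\le CR^{Ct-1/4}$. Letting $R\to\infty$, we obtain $w=0$ for $t<1/(4C)$. We repeat the argument to cover $[0,T]$.
\end{proof}

For item (b) we use vortices of unit size. There is one new difficulty. Diffusion makes the vortices overlap, so the sum of the radial solutions is no longer a solution. The error can trigger a distant vortex before the signal from its neighbor arrives. We prevent this by a small correction of the initial data.

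\begin{proof}[Proof of Theorem \ref{th:NS}\,(b)]
It is enough to treat $d=2$. Let $\Theta(x):=\log^\gamma(e+|x|)$. Since $\gamma>1$ is arbitrary, it is also enough to obtain the bounds $|u|\le C\Theta$ and $|\nabla u|\le C\Theta\log(2\Theta)$.

Fix $0<\beta\le\kappa^{1/\gamma}/200$ such that no eigenvalue of $L$ has real part $\beta$. Let $\mathcal E$ be the finite dimensional space of real functions in the range of $P_\beta$, and let $x_n:=(R_n,0)$. For $\xi_1,\dots,\xi_N$ in a fixed bounded subset of $\mathcal E$, consider the global smooth solution $u$ with initial vorticity
\begin{equation}\label{eq:data}
\sum_{n=1}^N\lambda_n\,(\omega_*+\xi_n)(x-x_n).
\end{equation}
Its vorticity is $\sum_n\omega_n$, where $\partial_t\omega_n+u\cdot\nabla\omega_n=\nu\Delta\omega_n$ and $\omega_n(0)$ is the $n$-th term of \eqref{eq:data}. Each $\omega_n$ has zero mean. With $u_n:=K*\omega_n$,
\[
\|\omega_n\|+\|\omega_n\|_{L^\infty}+\|u_n\|_{L^\infty}\le C\lambda_n .
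\]
All constants below are independent of $N$ and of the $\xi_n$.

\medskip
\noindent{\em Step 1: a priori bounds.} Fix $T$, and suppose that $|u|\le A\Theta$ up to a time $t\le T$, with $A\ge1$. Since $\Theta(x)\le C\lambda_n\langle x-x_n\rangle^{1/2}$, the maximum principle gives
\[
|\omega_n(x,t)|\le C\lambda_n\exp\big(CA\lambda_nt-\langle x-x_n\rangle^{1/2}\big).
\]
Take $A:=\lambda_j^2$ with $j$ large, depending on $T$. For $n\ge j$ we then have $|u_n|\le C\lambda_n/R_n$ on $B_{R_n/2}$. The terms with $n<j$ or $R_n\le2|x|$ contribute at most $C\lambda_j+C\Theta(x)$ to $|u(x)|$. Hence $|u|\le C\lambda_j\Theta\le A\Theta/2$. By continuity, the assumption holds on $[0,T]$.

Thus $u$ and its vorticity are $O(\Theta)$. Summing over $n$ in the same way shows that each derivative of $u(0)$ is $O(\Theta)$. On the length scale $1/\Theta(x)$ near $x$, the rescaled velocity, vorticity, and derivatives of the initial data are bounded. The interior regularity estimates for the vorticity equation (cf. \cite{Serrin}) therefore give, on $[0,T]$ and for all $j\ge0$,
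\begin{equation}\label{eq:tails}
\begin{split}
|\nabla^ju|&\le C_j\Theta^{j+1},\\
|\nabla^j\omega_n|&\le C_j\lambda_n^{j+1}\min\Big\{1,\exp\big(C\lambda_n-\tfrac12|x-x_n|^{1/2}\big)\Big\}.
\end{split}
\end{equation}
The logarithmic Calder\'on-Zygmund inequality on unit disks gives $|\nabla u|\le C\Theta\log(2\Theta)$.

The pressure is $\partial_i\partial_jE*(u_iu_j)$, where $u_i$ here denotes a component of $u$. We normalize it by $\p(0,t)=0$. For $|y|\ge2\langle x\rangle$, the difference of the kernels at $x-y$ and at $-y$ is $O(\langle x\rangle|y|^{-3})$. Hence $|\p|\le C\Theta^C$. By the equation and the splitting of the kernel used in \eqref{eq:pressure}, induction shows that every derivative of $u$ and $\p$ in $(x,t)$ is bounded by a power of $\Theta$.

In Steps 2 and 3 we have $t\le1$. By \eqref{eq:tails}, for $k\le n+1$ the part of $\omega_k$ outside of the disk $|x-x_k|\le\lambda_n^3$ is $O(R_{n+1}^{-10})$, together with its derivatives and in any polynomially weighted norm. We call errors of this kind {\em negligible}.

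Let $u_{>n}:=\sum_{k>n}u_k$, and define $X_n$ by $\dot X_n=u_{>n}(X_n,t)$, $X_n(0)=x_n$. Then $|X_n-x_n|\le C\lambda_{n+1}/R_{n+1}$. With $s=\lambda_nt$ we set
\begin{gather*}
W_n:=\lambda_n^{-1}\omega_n(X_n+y),\qquad V_n:=\lambda_n^{-1}\sum_{k<n}\omega_k(X_n+y),\\
F_n:=\lambda_n^{-1}\big(u_{>n}(X_n+y)-u_{>n}(X_n)\big).
\end{gather*}
The function $W_n$ solves \eqref{eq:V} with viscosity $\nu_n:=\nu/\lambda_n$ and external field $b_n:=K*V_n+F_n$. The function $V_n$ is transported by the same velocity $K*W_n+b_n$, with the same viscosity. For large $n$,
\begin{equation}\label{eq:bn}
|b_n|+R_n|\nabla b_n|\le CR_n^{-1}\ \text{ on }B_{R_n/4},\qquad|b_n(y)|\le C\Theta(y)\ \text{ on }\R^2 .
\end{equation}

\medskip
\noindent{\em Step 2: a solution that stays nearly radial.} Let $\overline W_n(s):=e^{\nu_ns\Delta}\omega_*$ and $w_n:=W_n-\overline W_n$. We claim that there is $n_1$ with the following property. For every $N\ge n_1$ one can choose the $\xi_n$, with $\xi_n=0$ for $n<n_1$, so that
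\begin{equation}\label{eq:quiet}
\|\xi_n\|\le R_n^{-1/3},\qquad\|w_n(s)\|\le CR_n^{-1/5}\quad\text{for }0\le s\le20\,\tau_{n+1},\ \ n_1\le n\le N .
\end{equation}

The function $w_n$ solves \eqref{eq:linear} with $U=K*W_n+b_n$ and with the additional source
\[
-(K*w_n)\cdot\nabla(\overline W_n-\omega_*)-b_n\cdot\nabla\overline W_n .
\]
Since $T_n\to0$, we have $\overline W_n\to\omega_*$ in the Schwartz space for the times considered. By \eqref{eq:bn}, the norm of the source is $o(\|w_n\|)+O(R_n^{-1})$.

Fix a large $S$, and let $k$ range over the integers with $0\le kS\le20\,\tau_{n+1}$. Set
\[
r_{n,k}:=w_n((k+1)S)-e^{SL}w_n(kS),\qquad\rho_{n,k}:=R_n^{-1/3}e^{\beta kS}.
\]
By the choice of $\beta$, $\rho_{n,k}\le R_n^{-1/5}$. Gronwall's inequality and Lemma \ref{lem:G} show that, for $n\ge n_1$ with $n_1$ large depending on $S$,
\begin{equation}\label{eq:implication}
\|w_n(kS)\|\le\tfrac15\rho_{n,k}\quad\Longrightarrow\quad\|r_{n,k}\|\le4\|w_n(kS)\|+C_SR_n^{-1}\le\rho_{n,k}.
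\end{equation}
This implication requires no assumption on the other vortices.

Let $\widehat r_{n,k}$ be the image of $r_{n,k}$ under the radial retraction onto the ball of radius $\rho_{n,k}$ in $L^1$. It depends continuously on $(\xi_{n_1},\dots,\xi_N)$. Define
\[
\Xi_{n,k}:=\sum_{j<k}e^{(k-1-j)SL}(I-P_\beta)\widehat r_{n,j}-\sum_{j\ge k}e^{(k-1-j)SL}P_\beta\widehat r_{n,j}.
\]
By Proposition \ref{prop:vortex}\,(i), we have $\|\Xi_{n,k}\|\le Ce^{-\beta S}\rho_{n,k}\le\frac15\rho_{n,k}$, provided that $S$ was chosen large enough. In particular, $(\xi_n)\mapsto(\Xi_{n,0})$ maps the product of the balls $\{\xi_n\in\mathcal E:\|\xi_n\|\le R_n^{-1/3}\}$ into itself. By Brouwer's theorem it has a fixed point.

For this fixed point, $w_n(0)=\Xi_{n,0}$. If $w_n(kS)=\Xi_{n,k}$, then $\widehat r_{n,k}=r_{n,k}$ by \eqref{eq:implication}, and hence $w_n((k+1)S)=\Xi_{n,k+1}$. Induction on $k$, with Gronwall's inequality between the times $kS$, proves \eqref{eq:quiet}.

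We interpolate between \eqref{eq:quiet} and \eqref{eq:tails} on $B_{2\lambda_n^3}$, and use \eqref{eq:tails} outside of this disk. This gives, for $t\le T_n$,
\begin{equation}\label{eq:C1}
\sup_y\langle y\rangle^4|\nabla(W_n-\omega_*)|\to0\qquad\text{as }n\to\infty .
\end{equation}

\medskip
\noindent{\em Step 3: the second solution.} From now on $u^N$ is the solution from Step 2. Let $\wt u^N$ be the solution obtained by adding $R_{N+1}^{-1}\re\phi$ to $\xi_N$. We mark its quantities, including the centers $\wt X_n$, by a tilde. Hypotheses (H1) and (H2) follow from Step 1 and \eqref{eq:C1}. We now prove (H3) with $R:=R_{n+1}$ and $\e_n:=\frac3{4\pi\kappa}R^{-4}$.

Let $n<N$, and let $M_j$ and $\wt M_j$ be the moments of $W_{n+1}$ and $\wt W_{n+1}$. In the first identity of \eqref{eq:moments} we may replace $b$ by $b-b(0)$. Also, $\re\phi$ has zero first moment. Hence \eqref{eq:bn} and \eqref{eq:quiet} give
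\begin{gather*}
|M_1|\le CR^{-1/3},\qquad|\wt M_1-M_1|\le\lambda_n^CR^{-2},\\
|M_2|+|\wt M_2|\le\lambda_n^C,\qquad|\wt M_2-M_2-\sigma_n|\le\lambda_n^CR^{-1}.
\end{gather*}
For $|x|\le4R_n$ we expand the kernel as in \eqref{eq:multipole} and discard the negligible tail. This gives
\[
\nabla u_{n+1}=-\frac{\lambda_{n+1}}{2\pi}\nabla\nabla^\perp\re\Big(\frac{M_1}{x-X_{n+1}}+\frac{M_2}{2(x-X_{n+1})^2}\Big)+O(\lambda_n^CR^{-5}),
\]
and the same formula holds with tildes. Since $R_n\le R^{1/100}$, replacing $x-X_{n+1}$ by $-R$ after the differentiation produces an error $O(R^{-4.3})$. The vortices with $k\ge n+2$ make a negligible contribution. Subtracting the two formulas, we obtain
\begin{equation}\label{eq:F}
\wt F_n-F_n=-\e_n\nabla^\perp\re(\sigma_n\zeta^2)+O\big(\e_nR^{-0.3}|y|\big)\qquad\text{on }B_{2R_n}.
\end{equation}
This holds trivially for $n=N$. By \eqref{eq:F} and \eqref{eq:C1},
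\begin{equation}\label{eq:H3a}
\big\|(\wt F_n-F_n)\cdot\nabla W_n+\e_n\re(\sigma_n\Phi)\big\|=o(h_n).
\end{equation}

It remains to estimate the field of $Y:=\wt V_n-V_n$. We have $Y(0)=0$ and
\[
Y_s+(K*\wt W_n+\wt b_n)\cdot\nabla Y-\nu_n\Delta Y=-(K*Y+K*Z_n+\wt F_n-F_n)\cdot\nabla V_n .
\]
Since $T_n\le T_k$ for $k<n$, we can use \eqref{eq:C1} for all but finitely many $k<n$, and \eqref{eq:tails} for the rest. For large $n$ this gives $\|\nabla V_n\|\le C$ and $[V_n]\le3\kappa[\omega_*]\le1/8$. Hence, by \eqref{eq:BS} and \eqref{eq:F},
\[
\frac d{ds}\|Y\|\le\tfrac18\|Y\|+CR_nh_n,\qquad\text{so that}\qquad\|Y\|\le CR_nh_n .
\]
The function $Y$ has zero mean. Up to a negligible tail, it is supported in a disk of radius $2R_{n-1}$ centered at $-x_n$. Therefore $|K*Y|\le CR_{n-1}R_n^{-2}\|Y\|$ on $B_{R_n/2}$, up to a negligible error, and
\[
\|(K*Y)\cdot\nabla W_n\|\le CR_{n-1}R_n^{-1}h_n+o(h_n)=o(h_n).
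\]
Together with \eqref{eq:H3a}, this proves (H3).

\medskip
\noindent{\em Step 4: the limit $N\to\infty$.} By Proposition \ref{prop:chain}, $\|Z_n\|\ge\eta/\|P\|$ at some time $t\le T_n$. We have $|\wt X_n-X_n|\to0$ and $\|\nabla W_n\|\le C$. By \eqref{eq:tails}, the other vortices are negligible on the disk $|x-x_n|\le\lambda_n^3$. Hence, for all large $n$ and all $N\ge n$,
\begin{equation}\label{eq:differ}
\max_{0\le t\le T_n}\int_{|x-x_n|\le\lambda_n^3}\big|\operatorname{curl}(\wt u^N-u^N)\big|\,dx\ge\frac{\eta\,\lambda_n}{2\|P\|}.
\end{equation}

By Step 1, along a subsequence both $u^N$ and $\wt u^N$, together with their pressures, converge in $C^\infty_{\rm loc}(\R^2\times[0,\infty))$ to solutions that satisfy the required bounds. The limits have the same initial data, because
\[
\|\wt u^N(0)-u^N(0)\|_{L^\infty}\le C\lambda_N/R_{N+1}\to0 .
\]
The inequality \eqref{eq:differ} passes to the limit for each fixed large $n$. Since $T_n\to0$, the two vorticities do not coincide on any interval $[0,T]$.
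\end{proof}

\appendix

\section{Basic properties of the unstable vortex}\label{ap:vortex}
In this Appendix we prove Proposition \ref{prop:vortex}.

\medskip
\noindent{\em Proof of (i).} This item holds for any radial $\omega_*\in C_c^\infty(B_2)$ with zero mean. The operators $T_0(s)$ of transport by $u_*$ are isometries of $L^1$, and $\B$ is compact. By Duhamel's formula, $e^{sL}-T_0(s)$ is compact, so the essential spectral radius of $e^{sL}$ is at most one. It follows that each half-plane $\{\re z\ge\beta\}$ with $\beta>0$ contains only finitely many points of the spectrum, that these are eigenvalues of finite algebraic multiplicity, and that the stated estimates hold \cite[Theorem V.3.1]{EN}.

If $(\lambda-L)z=z_1$ and $\re\lambda>0$, then
\[
z=\int_0^\infty e^{-\lambda s}T_0(s)(\B z+z_1)\,ds .
\]
The function $\B z$ has zero mean and is supported in $\operatorname{supp}\nabla\omega_*$, and $T_0(s)$ preserves both properties. On such functions, $\B$ maps $L^1$ to $L^{3/2}$ and $W^{k,3/2}$ to $W^{k+1,3/2}$. The norm of $T_0(s)$ on $W^{k,3/2}$ grows polynomially in $s$. By induction, all generalized eigenfunctions belong to $C_c^\infty(B_2)$ and have zero mean.

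\medskip
\noindent{\em Proof of (ii).} Let $\varphi\in C_c^\infty(-1,1)$ be even and non-negative, with integral one, and let $\varphi_\delta(q):=\delta^{-1}\varphi(q/\delta)$. We set $\omega_*:=H(r^2)$, where $H$ vanishes for large $q$ and
\[
H'(q)=-6\,\varphi_\delta(q-\tfrac13)+2\,\varphi_\delta(q-1).
\]
The mean of $\omega_*$ is zero because $\int qH'\,dq=0$. The angular velocity of $u_*$ is $\Omega(q)=\frac1{2q}\int_0^qH$. As $\delta\to0$, it tends uniformly to $2$ on the first component of $\operatorname{supp}H'$ and to $0$ on the second.

The operator $L$ commutes with rotations and with complex conjugation, and it vanishes on radial functions. It therefore suffices to consider the angular modes $e^{ik\theta}$ with $k\ge1$. In this mode, the generalized eigenfunctions with $\re\lambda>0$ have the form $H'(r^2)h(r^2)e^{ik\theta}$ with $h$ bounded, since $\lambda+ik\Omega$ does not vanish. The Green's function of the Laplacian in this mode gives
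\[
L\big(H'he^{ik\theta}\big)=-iH'(A_kh)e^{ik\theta},
\]
where
\[
A_kh(q):=k\Omega(q)h(q)+\frac12\int\Big(\frac{\min(q,q')}{\max(q,q')}\Big)^{k/2}h(q')H'(q')\,dq' .
\]

We regard $A_k$ as an operator on $L^2(|H'|\,dq)$, written in block form according to the two components of $\operatorname{supp}H'$. The function $H'$ has a fixed sign on each component, so the diagonal blocks are self-adjoint. For small $\delta$, the off-diagonal blocks have norm at most $C2^{-k/2}$. Hence there is $k_0$, independent of $\delta$, such that for $k\ge k_0$ the spectrum of $A_k$ lies within $1/20$ of the real axis.

For $k<k_0$ we rescale both components to $(-1,1)$. The Hilbert space is then independent of $\delta$, and $A_k$ converges in norm as $\delta\to0$. On functions with zero $\varphi$-mean on each component, the limit acts as multiplication by $2k$ on the first component and by $0$ on the second. On functions that are constant on each component, it acts as the matrix
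\[
\begin{pmatrix}2k-3&3^{-k/2}\\-3^{1-k/2}&1\end{pmatrix},
\qquad\text{with eigenvalues}\quad k-1\pm\sqrt{(k-2)^2-3^{1-k}} .
\]
These eigenvalues are real for $k\ne2$, and they are $1\pm i/\sqrt3$ for $k=2$.

Thus, for small $\delta$, the operator $L$ has an algebraically simple eigenvalue $\mu$ close to $1/\sqrt3-i$ in the mode $k=2$. All eigenvalues other than $\mu$ and $\bar\mu$ have real part at most $1/20<\frac18\re\mu$. Multiplying $\omega_*$ by $1/\re\mu$, we obtain (ii).

\medskip
\noindent{\em Proof of (iii).} Let $\Psi(r)e^{2i\theta}:=\Delta^{-1}\phi$. The eigenvalue equation reads
\[
\Psi''+\frac{\Psi'}r-\frac{4\Psi}{r^2}=g=\frac{2i\,\omega_*'(r)}{r\,(\mu+2i\Omega)}\,\Psi .
\]
This is a regular linear ordinary differential equation for $\Psi$ on $(0,\infty)$. For $r\ge2$ we have $\Psi=-\frac1{8\pi r^2}\int g|y|^2\,dy$. If this integral were zero, then $\Psi$ and $\phi$ would vanish identically. Hence $\int gr^2\,dy\ne0$.

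The transpose of $L$ is $z\mapsto u_*\cdot\nabla z+\Delta^{-1}(\nabla^\perp z\cdot\nabla\omega_*)$. The bounded function
\[
\phi^*:=\frac{\Psi}{\mu+2i\Omega}\,e^{-2i\theta}
\]
satisfies $\nabla^\perp\phi^*\cdot\nabla\omega_*=ge^{-2i\theta}$, and it is therefore an eigenfunction of the transpose with eigenvalue $\mu$. Since $\mu$ is simple, $\ell(z)=c\int\phi^*z\,dy$ with $c\ne0$. Finally, $\Phi=-2ir\omega_*'(r)e^{2i\theta}$, so that
\[
\ell(\Phi)=-c\int gr^2\,dy\ne0,\qquad\ell(\bar\Phi)=0 .
\]
This completes the proof of Proposition \ref{prop:vortex}.\qed

\end{document}
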